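# Sharp orders for the diffusivity of lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the order of the diffusivity $D(t)$ of speed change exclusion processes with Bernoulli invariant measures in every case where it diverges. In one dimension it is $t^{1/3}$ if the flux has non-zero curvature, and $(\log t)^{1/2}$ at a generic inflection point. In two dimensions it is $(\log t)^{2/3}$. The upper and lower bounds match up to constants and hold at every large time. No attractiveness, solvability or weak asymmetry is assumed.

## 1. Introduction

A driven lattice gas is a microscopic version of the noisy conservation law
$$\partial_t\rho+\nabla\cdot j(\rho)=\Delta\rho+\nabla\cdot\xi .$$
A short heuristic predicts its diffusivity. Let $m\ge2$ be the order of the first non-linear term of $j$ at the equilibrium density. If fluctuations spread over a volume $V(t)$, the current correlations should decay like $V^{1-m}$, so that $D'(t)\approx V(t)^{1-m}$. Here $V=\sqrt{tD}$ in $d=1$. In $d=2$ only one direction is enhanced, and $V=t\sqrt D$. This gives $t^{1/3}$, $(\log t)^{1/2}$ and $(\log t)^{2/3}$ for $(d,m)=(1,2)$, $(1,3)$ and $(2,2)$, as does mode coupling theory [vBKS, QV13].

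Quastel and Valkó [QV13] proved superdiffusivity in these three cases for a general class of gases. Their bounds on the Laplace transformed diffusivity are, respectively,
$$\lambda^{-1/4}\lesssim\hat D\lesssim\lambda^{-1/2},\qquad \log\log\tfrac1\lambda\lesssim\hat D\lesssim\log\tfrac1\lambda,\qquad(\log\tfrac1\lambda)^{1/2}\lesssim\hat D\lesssim\log\tfrac1\lambda .$$
We close all three gaps under the same assumptions.

More was known when the jump rates do not depend on the configuration. In $d=1$, Balázs and Seppäläinen [BS] proved $D(t)\asymp t^{1/3}$ for nearest neighbour exclusion. For finite range exclusion, [QV07, QV08] obtained this order for the Laplace transform, together with the pointwise upper bound. In $d=2$, following [LQSY], Yau [Y] found the exponent $2/3$ for one model at density $1/2$.

Recently Moulard [M] proved $D(t)\sim c(\log t)^{2/3}$, with explicit $c$, and a Gaussian scaling limit for two dimensional finite range exclusion with asymmetry along one axis. He notes that his method gives two-sided bounds without the last restriction. For stochastic Burgers equations in $d=2$ see [DH, CMT, CKM]. We know of no earlier proof of any of the three exponents for general speed change rates, or of the exponent $1/2$ at an inflection point for any lattice gas.

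There are two arguments. For the order $t^{1/3}$ we use the discrete time exclusion processes that commute with TASEP. Their logarithmic derivatives, combined with coefficients of either sign, imitate a given gas to any finite order at the chosen density. This yields one test function that works for every gas.

In the two critical cases the test function is a cascade of well separated Fourier modes, for which a reduced resolvent equation can be solved exactly. Its recursion is a variant of those in [Y, CMT], and its scale by scale form is close in spirit to [CMOW]. The main work there is to estimate the rest of the generator uniformly in the degree.

## 2. Model and main results

Let $\tau_x$ be the shift on functions of $\eta\in\{0,1\}^{\mathbb Z^d}$, with $\tau_x\eta_0=\eta_x$. Let $\eta^{x,y}$ be $\eta$ with the values at $x$ and $y$ exchanged. The generator is
$$Lf(\eta)=\sum_{x,y}(\tau_xr_y)(\eta)\,\eta_x(1-\eta_{x+y})\,[f(\eta^{x,x+y})-f(\eta)].$$
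We make the three assumptions of [QV13].

*Local evolution.* Each $r_y\ge0$ is a local function not depending on $\eta_0,\eta_y$, and only finitely many are non-zero.

*Divergence condition.* There are local $R_i$ with $\sum_yr_y(\eta_y-\eta_0)=\sum_i(R_i-\tau_{e_i}R_i)$.

*Coercivity.* The $y$ for which $r_y+\tau_yr_{-y}$ never vanishes generate $\mathbb Z^d$.

Then the Bernoulli measures $\pi_\theta$ are invariant, $L^*$ is obtained by reversing all jumps, and the Dirichlet form is comparable to that of symmetric simple exclusion [QV13, §2]. Fix $\rho\in(0,1)$, and put $\chi=\rho(1-\rho)$ and $E=E_\rho$. The macroscopic flux and the first coordinate of the microscopic flux are
$$j(\theta)=\sum_yy\,E_\theta[r_y\eta_0(1-\eta_y)],\qquad W=\sum_yy_1r_y\eta_0(1-\eta_y).$$
With $S(x,t)=\chi^{-1}\mathrm{Cov}(\eta_x(t),\eta_0(0))$, the diffusivity in the first coordinate is
$$D(t)=\frac1t\sum_x(x_1-j_1'(\rho)t)^2S(x,t),\qquad\hat D(\lambda)=\lambda^2\int_0^\infty e^{-\lambda t}\,tD(t)\,dt .$$
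Constants $c,C$, including those implicit in $\asymp$, may depend on the rates and on $\rho$.

**Theorem 1.** *Under the three assumptions, for all large $t$:*

*(a) If $d=1$ and $j''(\rho)\ne0$, then $D(t)\asymp t^{1/3}$.*

*(b) If $d=1$, $j''(\rho)=0$ and $j'''(\rho)\ne0$, then $D(t)\asymp(\log t)^{1/2}$.*

*(c) If $d=2$ and $j_1''(\rho)\ne0$, then $D(t)\asymp(\log t)^{2/3}$.*

*The same bounds hold for $\hat D(1/t)$.*

**Remark.** In all other cases $\hat D$ is bounded [QV13, Theorem 1], and then so is $D$, by Lemma 12 below. We do not prove that the normalized diffusivities converge. For the exclusion processes treated in [M], the result there is stronger than (c).

Let $\mathcal Q$ be the class of functions that can be approximated uniformly by functions of $(\eta_x)_{|x|\le r}$ with error $O(r^{-k})$ for every $k$. On $\mathcal Q$ put
$$\langle\!\langle f,g\rangle\!\rangle=\sum_x\mathrm{Cov}(f,\tau_xg)-\chi\,\partial_\rho E_\rho f\;\partial_\rho E_\rho g.\tag{2.1}$$
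Let $\mathcal H$ be the resulting Hilbert space, with norm $\|\cdot\|$. It is graded by the degree $|\Lambda|$ in the basis $\hat\eta_\Lambda=\prod_{x\in\Lambda}\chi^{-1/2}(\eta_x-\rho)$, and (2.1) discards degrees zero and one. Write $\Gamma_f$ for the formal sum $\sum_x\tau_xf$, and set
$$\mathcal D(f)=\sum_iE[\Gamma_f(\eta^{0,e_i})-\Gamma_f(\eta)]^2,\qquad\|f\|_1^2=\lambda\|f\|^2+\mathcal D(f).$$
Let $\|\cdot\|_{-1}$ be the dual norm, tested on local functions. The norm of $L^2(\pi_\rho)$ is $\|\cdot\|_2$.

The operators $L$ and $L^*$ generate contraction semigroups on $\mathcal H$, with the local functions as a core. By the comparison of Dirichlet forms,
$$\langle\!\langle f,(\lambda-L)f\rangle\!\rangle\asymp\|f\|_1^2,\qquad\|(L+L^*)f\|_{-1}\le C\|f\|_1 .\tag{2.2}$$
By Lemma 12 in the Appendix, it suffices to prove the bounds of Theorem 1 for $\sigma(1/t)$, where
$$\sigma(\lambda)=\langle\!\langle W,(\lambda-L)^{-1}W\rangle\!\rangle .$$
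We use the standard variational bounds in the following form.

**Lemma 2.** *For $f\neq0$ and $g$ in the domain of $L$,*
$$\frac{c\,\langle\!\langle W,f\rangle\!\rangle^2}{\|f\|_1^2+\|Lf\|_{-1}^2}\le\sigma(\lambda)\le C\big(\|g\|_1^2+\|W+Lg\|_{-1}^2\big).$$

*Proof.* The function $u^*=(\lambda-L^*)^{-1}W$ has $\|u^*\|_1^2\asymp\sigma$. The lower bound follows from $\langle\!\langle W,f\rangle\!\rangle=\langle\!\langle u^*,(\lambda-L)f\rangle\!\rangle$. For the upper bound, apply duality and (2.2) to
$$\sigma=\langle\!\langle u^*,W+Lg-\lambda g\rangle\!\rangle+\langle\!\langle W+Lg,g\rangle\!\rangle-\langle\!\langle Lg,g\rangle\!\rangle .\qquad\square$$

## 3. Key tools and proofs of the main results

### 3.1. Comparison with a commuting family

Here $d=1$. A height function is a map $h:\mathbb Z\to\mathbb Z$ with $\eta_x=h_{x-1}-h_x$. A jump from $x$ to $x+1$ raises $h_x$ by one. We work with functions $F=h_0+f$, where $f\in\mathcal Q$.

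A *block operator* on an interval $I$ is a matrix $b$ on $\{0,1\}^I$ that conserves the number of particles and satisfies $b1=0$. Its entries may have either sign. It acts on functions of $h$, leaving the heights outside $I$ fixed. Its transpose is $b^*$.

Call $B=\sum_x\tau_xb\tau_{-x}$ *admissible, with potential* $R\in\mathcal Q$, if

- $b=\sum_nb_n$, with $b_n$ a block operator on $[-n,n]$;
- the sup norms of the operators $b_n$ and $b_n^*$ decay exponentially;
- $b^*1=R-\tau_1R$.

In $\mathcal H$ we then have $BF=b\Gamma_F$. The divergence condition says that $L$ is admissible, and $Lh_0=W$ in $\mathcal H$.

Let $\ell_x$ be the generator of a rate one jump from $x$ to $x+1$ under exclusion. Then $L^{\rm T}=\sum_x\ell_x$ generates TASEP. For $0\le q\le1/10$ put
$$T_x(q)=1+q\ell_x,\qquad U_q=\lim_{N\to\infty}T_N(q)T_{N-1}(q)\cdots T_{-N}(q).$$
This is one step of TASEP with sequential update from right to left, each bond being active with probability $q$.

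**Lemma 3.** *The $U_q$ preserve every $\pi_\theta$. They commute with each other and with $e^{tL^{\rm T}}$. Moreover $\partial_qU_qF=H_qU_qF$, where $H_q$ is admissible, uniformly in $q$, with a potential $R_q$ satisfying $E_\theta R_q=-\theta/(1-q\theta)$.*

**Lemma 4.** *Uniformly in $q$, $\|U_q^nh_0-h_0\|\le Cn^{2/3}$.*

Given $\eta$ outside $I$, let $\mathrm{osc}_I\Gamma_F$ be the largest change of $\Gamma_F$ under a rearrangement in $I$, the maximum being taken over all configurations in $I$. Put $\omega_r(F)=\|\mathrm{osc}_{[-r,r]}\Gamma_F\|_2$.

**Lemma 5** (Sector bound). *Let $B$ be admissible, and suppose that the first $27$ derivatives of $E_\theta R$ vanish at $\rho$. Then*
$$\|BF\|_{-1}\le C\sup_{r\ge1}r^{-5}\omega_r(F).$$
*The constant depends on $B$ only through the bounds on $b_n$ and $R$.*

An update at bond $x$ replaces $h_x$ by $\min(h_{x-1},h_{x+1}+1)$. So after any sequence of the above evolutions, the height at the origin is
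$$\Phi(h)=\min_x(h_x+\Xi_x),\tag{3.1}$$
with random $\Xi_x\in\mathbb Z\cup\{\infty\}$ independent of $h$, of which finitely many are finite.

**Lemma 6** (Oscillation bound). *If $F=h_0+f$, with $f\in\mathcal Q$, is the expectation of a map of the form (3.1), then $\omega_r(F)\le Cr^5(1+\mathcal D(f))^{1/2}$, with $C=C(\rho)$.*

These four lemmas are proved in Section 4.

### 3.2. Test functions for the critical cases

Now $(d,m)=(1,3)$ or $(2,2)$. Put $\zeta=d/(d+1)$ and $s_\lambda=\frac12\log(1/\lambda)$.

The coefficients of $\Gamma_f$ identify $f\in\mathcal H$ with a sequence of symmetric, translation invariant kernels on tuples of $n\ge2$ distinct sites. Let $\mathcal F$ be the space of such kernels on all tuples, with
$$\langle f,g\rangle=\sum_n\frac1{n!}\sum_{x:\,x_1=0}f(x)g(x)=\int\overline{\hat f}\,\hat g\,d\xi,\qquad\|f\|_{\pm1}^2=\int(\lambda+|\xi|^2)^{\pm1}|\hat f|^2d\xi .$$
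Here $\xi$ is a collection of momenta in the torus $[-\pi,\pi)^d$, called *legs*, with sum zero. Its Euclidean norm is $|\xi|$. In degree $n$, $d\xi$ is $1/n!$ times normalized Haar measure. The restriction map $\iota:\mathcal F\to\mathcal H$ satisfies $\|\iota f\|_1\le C\|f\|_1$.

Fix a large constant $s_*$. The *depth* of $z=(z_1,\dots,z_m)$, where $\sum z_i=0$, is $s=\log(1/|z|)$. Call $z$ a *cluster* if $s\ge s_*$ and $\min|z_i|\ge|z|/s^2$. In both cases clusters range over a two dimensional space. Write $s'\prec s$ if $s'+10\log s'\le s$.

We define *combs* recursively. A comb of the first generation is a cluster of depth $\prec s_\lambda$, and all its legs are *new*. Suppose that a comb has last cluster $z$, of depth $s$. Choose one of its new legs $k$, and a cluster $z'$ of depth $\prec s$. Replacing $k$ by the $m$ legs $k/m+z_i'$ gives a *child*. The new legs of the child are these $m$ legs, and its last cluster is $z'$.

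Below, $z$ and $s$ always refer to the last cluster of a comb. By induction, the new legs are within $|z|s^{-10}$ of the $z_i$, and the other legs have size at most $2|z|s^{-10}$. This has three consequences.

- The new legs are the $m$ largest, so a comb determines its ancestors. Also $\lambda+|\xi|^2\asymp|z|^2$, and the legs sum to zero in $\mathbb R^d$.
- Call $\xi$ *$N$-sparse* if each shell $2^{-i}\le|k|<2^{1-i}$ contains at most $N$ legs. Then combs are $m$-sparse.
- The $i$-th largest leg of a comb has size at most $Ce^{-ci\log i}$.

A function is called $N$-sparse if its Fourier transform is supported on $N$-sparse collections.

Let $\gamma\ne0$ be the vector given by Lemma 9 below. Define, by induction on the depth,
$$G(z)=|z|^2+\Sigma(s)\sum_i(\gamma\cdot z_i)^2,\qquad\Sigma(s)=\frac1{m!}\int_{\text{clusters of depth}\,\prec\, s}\frac{dz'}{G(z')}.$$
If $\xi^+$ is a child of $\xi$, obtained from the new leg near $z_i$, put
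$$\widehat{\mathcal Bf}(\xi^+)=\mathrm i\,(\gamma\cdot z_i)\,\hat f(\xi).$$
Put $\widehat{\mathcal Bf}=0$ elsewhere. Let $\hat\delta$ be the indicator of the first generation. Define $u$ on combs, one generation at a time, by $Gu=\delta+\mathcal Bu$. It is real and of finite degree.

On children, $d\xi^+$ is $d\xi$ times the sum over $i$ times $dz'/m!$. Therefore $\mathcal B^*u=(G-|z|^2)u$, and
$$\delta+(\mathcal B-\mathcal B^*)u=|z|^2u.\tag{3.2}$$
Put $\Omega(\xi)=|z|^2+(\log s)^3\sum_i(\gamma\cdot z_i)^2$.

**Lemma 7.** *We have $\langle\delta,u\rangle=\Sigma(s_\lambda)\asymp s_\lambda^\zeta$ and $\int\Omega|\hat u|^2\le Cs_\lambda^\zeta$.*

*Proof.* We use polar coordinates. In $d=1$, $\sum(\gamma z_i)^2=\gamma^2|z|^2$. In $d=2$, $\int(1+y\cos^2\vartheta)^{-1}d\vartheta\asymp(1+y)^{-1/2}$. Hence
$$\Sigma(s)\asymp\int_{s_*\le s'\prec s}(1+\Sigma(s'))^{-1/d}\,ds'.$$
Since $\Sigma$ is non-decreasing, $\Sigma(s)\ge cs(1+\Sigma(s))^{-1/d}$ for $s\ge2s_*$. So $1+\Sigma(s)\ge cs^\zeta$. Substituting this back gives $\Sigma(s)\le Cs^\zeta$.

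By construction, $(G-|z|^2)|\hat u(\xi)|^2$ is the integral of $G|\hat u|^2$ over the children of $\xi$. Thus $G|\hat u(\xi)|^2$ is the total of $|z|^2|\hat u|^2$ over $\xi$ and its descendants. Integrating over the first generation gives
$$\int|z|^2|\hat u|^2=\Sigma(s_\lambda)=\langle\delta,u\rangle .$$

Let $\nu(a)$ be the integral of $\sum(\gamma\cdot z_i)^2|\hat u|^2$ over combs of depth at least $a$. Consider their children of depth $\prec a$. None of these descends from another, and the integral of $G|\hat u|^2$ over them is $\Sigma(a)\nu(a)$. So $\Sigma(a)\nu(a)\le\Sigma(s_\lambda)$. Also $\nu(a)\le C\Sigma(s_\lambda)$. Hence $\nu(a)\le Ca^{-\zeta}\Sigma(s_\lambda)$, and this tail bound absorbs the weight $(\log s)^3$. $\square$

### 3.3. Removal of the hard core and reduction of the generator

Let $A=(L-L^*)/2$, and let $P_N$ be the projection of $\mathcal F$ onto the $N$-sparse functions. The next three lemmas are proved in Section 5. They replace the hard core removal and reduction lemmas of [LQSY, QV13], and their constants do not depend on the degree.

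**Lemma 8.** *The kernel of each local $v$ has an extension $\tilde v\in\mathcal F$ such that $\|P_N\tilde v\|_1\le e^{CN^2}\|v\|_1$ for all $N\geq1$.*

Define $\widehat{\mathcal Af}(\xi)=\sum_p\mathrm i(\gamma\cdot k)\hat f(k,\xi\setminus p)$. The sum is over the sets $p$ of $m$ legs of $\xi$, and $k$ is the sum of the legs in $p$.

**Lemma 9.** *In cases (b) and (c) there is a non-zero multiple $\gamma$ of $j^{(m)}(\rho)$ such that, for local $v$ and $\hat f$ supported on combs,*
$$\big|\langle\!\langle v,A\iota f\rangle\!\rangle-\langle\tilde v,(\mathcal A-\mathcal A^*)f\rangle\big|\le C\|v\|_1\|f\|_1 .$$

**Lemma 10.** *For such $f$,* $\ \|(\mathcal A-\mathcal B)f\|_{-1}^2+\|(\mathcal A^*-\mathcal B^*)f\|_{-1}^2\le C\int\Omega|\hat f|^2$.

### 3.4. Proofs of the main results

*Proof of the upper bound in Theorem 1(a).* Let $W^{\rm T}=\eta_0(1-\eta_1)$ and $u^{\rm T}=(\lambda-L^{\rm T})^{-1}W^{\rm T}$. For TASEP, $D(t)\asymp t^{1/3}$ for $t\ge1$ [BS]. By Lemma 12,
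$$\sigma^{\rm T}:=\langle\!\langle W^{\rm T},u^{\rm T}\rangle\!\rangle\asymp\|u^{\rm T}\|_1^2\asymp\lambda^{-1/3}.$$

Let $n=\lfloor\varepsilon/\lambda\rfloor$, where $\varepsilon$ is a small constant fixed in the next proof. Let $\mathbf q=(q_1,\dots,q_{27})$ range over a product of disjoint closed subintervals of $(0,1/10)$. Define
$$h_0+g_{\mathbf q}=\prod_iU_{q_i}^nh_0,\qquad F_{\mathbf q}=h_0+f_{\mathbf q}=\lambda(\lambda-L^{\rm T})^{-1}(h_0+g_{\mathbf q}).$$
Each $U_q$ is a contraction of $\mathcal H$, so telescoping and Lemma 4 give $\|g_{\mathbf q}\|\le Cn^{2/3}$. Since $f_{\mathbf q}=u^{\rm T}+\lambda(\lambda-L^{\rm T})^{-1}g_{\mathbf q}$, (2.2) gives
$$\|f_{\mathbf q}\|_1\le\|u^{\rm T}\|_1+C\sqrt\lambda\,\|g_{\mathbf q}\|\le C\lambda^{-1/6}.\tag{3.3}$$
By Lemma 3, $\partial_{q_i}f_{\mathbf q}=nH_{q_i}F_{\mathbf q}$.

The $k$-th derivative of $E_\theta R_q$ at $\rho$ is $-k!\,q^{k-1}(1-q\rho)^{-k-1}$. Up to non-zero row and column factors, these numbers form a Vandermonde matrix in the distinct points $q_i/(1-q_i\rho)$. So there are smooth functions $c_i(\mathbf q)$ such that
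$$B_{\mathbf q}=L-\sum_ic_i(\mathbf q)H_{q_i}$$
satisfies the hypothesis of Lemma 5. By Lemmas 5 and 6 and (3.3), $\|B_{\mathbf q}F_{\mathbf q}\|_{-1}\le C\lambda^{-1/6}$.

Fix a smooth probability density $\phi$ supported inside the range of $\mathbf q$, and put $g=\int f_{\mathbf q}\phi\,d\mathbf q$. Integration by parts gives
$$W+Lg=\int LF_{\mathbf q}\,\phi\,d\mathbf q=-\frac1n\sum_i\int f_{\mathbf q}\,\partial_{q_i}(c_i\phi)\,d\mathbf q+\int B_{\mathbf q}F_{\mathbf q}\,\phi\,d\mathbf q .$$
Since $\|f_{\mathbf q}\|_{-1}\le\lambda^{-1}\|f_{\mathbf q}\|_1$, we obtain
$$\|g\|_1+\|W+Lg\|_{-1}\le C_\varepsilon\lambda^{-1/6}.\tag{3.4}$$
Lemma 2 gives $\sigma\le C\lambda^{-1/3}$. $\square$

*Proof of the lower bound in Theorem 1(a).* The function $g$ does not depend on $L$. Let $\Theta$ be reflection in space. The gas $\Theta L\Theta$ satisfies our assumptions and has microscopic flux $-\Theta W$. Applying (3.4) to it gives $\|L\Theta g-W\|_{-1}\le C_\varepsilon\lambda^{-1/6}$. Hence $f=g+\Theta g$ satisfies
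$$\|f\|_1+\|Lf\|_{-1}\le C_\varepsilon\lambda^{-1/6}.$$

In $\mathcal H$ we have $\Theta W^{\rm T}=W^{\rm T}$. Also $\lambda\|(\lambda-L^{{\rm T}*})^{-1}W^{\rm T}\|^2\le\sigma^{\rm T}$. So, for small $\varepsilon$,
$$\tfrac12\langle\!\langle W^{\rm T},f\rangle\!\rangle=\langle\!\langle W^{\rm T},g\rangle\!\rangle\ge\sigma^{\rm T}-C\sqrt{\lambda\sigma^{\rm T}}\,n^{2/3}\ge c\lambda^{-1/3}.$$

The local function $W'=W+\frac12j''(\rho)W^{\rm T}$ satisfies $\partial_\rho^2E_\rho W'=0$. Every such function has $\|W'\|_{-1}^2\le C\log(1/\lambda)$ [QV13, §3.1]. Since $j''(\rho)\neq0$, it follows that $|\langle\!\langle W,f\rangle\!\rangle|\ge c\lambda^{-1/3}$. Lemma 2 gives $\sigma\ge c\lambda^{-1/3}$. $\square$

*Proof of Theorem 1(b) and (c).* By (2.2) we may replace $L$ by $A$ in Lemma 2. Elements of finite degree are in the domain; see the proof of Lemma 9.

Let $w\in\mathcal F$ be the kernel of $W$, extended by zero. In degree $n$, $\hat w$ is smooth and $\hat w(0)=\chi^{n/2}j_1^{(n)}(\rho)$. Put $\kappa=\chi^{m/2}j_1^{(m)}(\rho)\ne0$. We claim that
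$$\|w-\kappa\delta\|_{-1}^2\le C\log s_\lambda.\tag{3.5}$$
Above degree $m$, $|\xi|^{-2}$ is integrable. Below degree $m$, $\hat w=O(|\xi|)$. In degree $m$, $\hat w=\kappa+O(|\xi|)$, and the integral of $(\lambda+|\xi|^2)^{-1}$ off the first generation is $O(\log s_\lambda)$. This proves (3.5).

The function $w+\kappa(\mathcal A-\mathcal A^*)u$ is $N$-sparse for a fixed $N$. By (3.2), (3.5) and Lemmas 7 and 10, its squared $\|\cdot\|_{-1}$ norm is at most $Cs_\lambda^\zeta$. By Lemmas 8 and 9, $g=\kappa\iota u$ satisfies
$$\|g\|_1^2+\|W+Ag\|_{-1}^2\le Cs_\lambda^\zeta .$$
This gives the upper bound.

For the lower bound let $f$ be the part of $u$ on odd generations. The even generations of (3.2) give $(\mathcal B-\mathcal B^*)f=|z|^2(u-f)$. The same lemmas then give $\|\iota f\|_1^2+\|A\iota f\|_{-1}^2\le Cs_\lambda^\zeta$. By (3.5),
$$\langle\!\langle W,\iota f\rangle\!\rangle=\langle w,f\rangle=(\kappa+o(1))\,\Sigma(s_\lambda).$$
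Lemma 2 gives $\sigma\ge cs_\lambda^\zeta$. $\square$

## 4. Proof of the comparison lemmas

*Proof of Lemma 3.* Write $U_q^N$ for the finite product. Information does not pass an inactive bond, so ranges of dependence have geometric tails. This justifies the limits $N\to\infty$ below, and shows that the operators preserve $\mathcal Q$ and $h_0+\mathcal Q$.

*Commutation.* This is the usual Yang–Baxter argument; see [FK, GM]. One checks that $\ell_x^2=-\ell_x$ and $\ell_x\ell_{x\pm1}\ell_x=0$. If $1-p=(1-q)(1-s)$, it follows that
$$T_x(p)=T_x(q)T_x(s),\qquad T_{x+1}(s)\,T_x(p)T_{x+1}(q)=T_x(q)T_{x+1}(p)\,T_x(s).$$
Non-adjacent bonds commute, so
$$U_p^NU_q^N=T_N(q)T_N(s)\,[T_{N-1}(p)T_N(q)]\cdots[T_{-N}(p)T_{-N+1}(q)]\,T_{-N}(q).$$
Moving $T(s)$ to the right exchanges $p$ and $q$ in each bracket and gives $U_q^NU_p^N$. Differentiating at $p=0$ gives commutation with the finite volume TASEP generator, and hence with its semigroup.

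*Invariance.* Let $\mu_x=1-q\eta_x$. Then $T_x^*\mu_{x+1}=\mu_x$. Thus $E_\theta[\mu_{N+1}U_q^Nf]=E_\theta[\mu_{-N}f]$, and invariance follows as $N\to\infty$.

*The derivative.* Put $q'=q/(1-q)$. Then $T_x^{-1}=1-q'\ell_x$ and $\ell_xT_x=(1-q)\ell_x$. Differentiating the product gives $H_q=\sum_x\tau_xb\tau_{-x}$, where
$$b=\lim_nc_n,\qquad c_n=(1-q)^{-1}\,T_n\cdots T_1\,\ell_0\,T_1^{-1}\cdots T_n^{-1}.$$
The differences $d_n=c_n-c_{n-1}$, with $d_0=c_0$, are block operators on $[0,n+1]$. Since $T_n$ commutes with $c_{n-2}$, we have $d_n=q[\ell_n,d_{n-1}]T_n^{-1}$. As $4q(1+2q')\le1/2$, the norms of $d_n$ and $d_n^*$ are $O(2^{-n})$.

*The potential.* Direct computation gives
$$\frac{\ell_0^*\mu_1}{1-q}=\eta_1-(T_0^*)^{-1}\eta_0,\qquad(T_x^*)^{-1}\eta_x=\frac{\eta_x\mu_{x+1}}{1-q}-q'(1-\eta_x)\eta_{x+1}.$$
By the first identity, $c_n^*\mu_{n+1}=\Psi_1-\Psi_0$, where $\Psi_i=(T_n^*)^{-1}\cdots(T_i^*)^{-1}\eta_i$. Iterating the second gives $\Psi_i=-\mu_{n+1}\tau_iR_q+O(2^{-n})$, with
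$$R_q=-\frac1{1-q}\sum_{k\ge0}(-q')^k(1-\eta_0)\cdots(1-\eta_{k-1})\,\eta_k .$$
On the other hand, $c_n^*\mu_{n+1}=\mu_{n+1}\,b^*1+O(2^{-n})$. Hence $b^*1=R_q-\tau_1R_q$. Summing the geometric series gives $E_\theta R_q$. $\square$

*Proof of Lemma 4.* We adapt the argument of [CG, BCS]. The mean current per step is $j_q(\theta)=q\theta(1-\theta)/(1-q\theta)$. The updates preserve the order of configurations, so
$$P(Z_\theta=x)=\frac{\mathrm{Cov}_\theta(\eta_0(n),\eta_x(0))}{\theta(1-\theta)}$$
defines a probability law. The proof of Lemma 12(i), followed by Jensen's inequality, gives
$$EZ_\theta=-nj_q'(\theta),\qquad\|U_q^nh_0-h_0\|^2\le\chi\,\mathrm{Var}Z_\rho .$$

Write $h_0(n)$ as in (3.1). Adding a particle at $z$ lowers $h$ by one on $[z,\infty)$. This lowers $h_0(n)$ exactly when (3.1) has a minimizer $\ge z$. Thus
$$P(Z_\theta\ge z)=P_\theta(\text{some minimizer is}\ge z\mid\eta_z=0),$$
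$$P(Z_\theta<z)=P_\theta(\text{some minimizer is}<z\mid\eta_z=1).\tag{4.1}$$
Couple the densities monotonically, with the same $\Xi$. For $\theta>\rho$ the difference $h^\theta-h^\rho$ is non-increasing, so the largest minimizer moves to the right. Hence $Z_\theta$ is stochastically increasing in $\theta$.

Let $Y_\theta=h_0(n)-h_z(0)$ at density $\theta$. Its mean is $nj_q(\theta)+\theta z$, and $\tau_{x-1}Y_\theta-\tau_xY_\theta=\eta_x(n)-\eta_{x+z}(0)$. So $K(x)=\mathrm{Cov}(Y_\theta,\tau_xY_\theta)$ satisfies
$$2K(x)-K(x-1)-K(x+1)=\theta(1-\theta)\big[2\delta_{x,0}-P(Z_\theta=z+x)-P(Z_\theta=z-x)\big].$$
Summing against $|x|$ gives $\mathrm{Var}\,Y_\theta=\theta(1-\theta)E|Z_\theta-z|$.

Put $\bar z=EZ_\rho$ and $M=E|Z_\rho-\bar z|$. Let $z=\bar z+y$ with $0<y\le C_0n$, and let $\theta=\rho+c_0y/n$ with $c_0$ small. Then $EY_\theta-EY_\rho\ge cy^2/n$. By stochastic monotonicity,
$$E|Z_\theta-z|\le M+y+EZ_\theta-EZ_\rho\le M+Cy .$$
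If $h^\rho$ has a minimizer $\ge z$, using it as a candidate for $h^\theta$ shows that $Y_\theta\le Y_\rho$. So (4.1) and Chebyshev's inequality bound the right tail of $Z_\rho$. The left tail is treated in the same way with $\theta<\rho$. We get
$$P(|Z_\rho-\bar z|\ge y)\le Cn^2(M+y)\,y^{-4}.\tag{4.2}$$
The range of dependence is at most $n$ plus a sum of $n$ independent geometric variables. So for large $C_0$ and $y>C_0n$ the left side is at most $Ce^{-cy}$, and (4.2) still holds.

Integrating (4.2) gives $M\le a+Cn^2(Ma^{-3}+a^{-2})$ for every $a\geq1$. Taking $a$ to be a large multiple of $n^{2/3}$ gives $M\le Cn^{2/3}$. A second use of (4.2) gives $\mathrm{Var}Z_\rho\le Cn^{4/3}$. $\square$

Let $\Pi_I$ be the average over rearrangements in an interval $I$. Symmetric simple exclusion on $I$ has spectral gap at least $c|I|^{-2}$, for every number of particles [Q]. So for $\Gamma=\Gamma_f$ or $\Gamma_F$,
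$$\|\Gamma-\Pi_I\Gamma\|_2^2\le C|I|^3\,E[\Gamma(\eta^{0,1})-\Gamma(\eta)]^2.\tag{4.3}$$

*Proof of Lemma 5.* We split $B$ into divergence free pieces, as in Varadhan's sector condition [V], but on dyadic scales, as in [GJ]. For a block operator put $|b|=\|\sum_{\eta'}|b(\cdot,\eta')|\,\|_2$.

*Step 1.* Let $I=[-r,r]$ and $I'=[-r,r-1]$. Suppose that $b$ is a block operator on $I$ with $b^*1=Q-\tau_1Q$, where $Q$ depends only on the sites of $I'$ and $\Pi_{I'}Q=0$. We claim that
$$\|b\Gamma_F\|_{-1}\le Cr^{3/2}\,(|b|+\|Q\|_2)\,\omega_r(F).\tag{4.4}$$
The block operator $a=\Pi_{I'}(Q\,\cdot)$ has $a^*1=Q$ and $|a|\le\|Q\|_2$. Put $b'=b-a+\tau_1a\tau_{-1}$. Then $b'\Gamma_F=b\Gamma_F$ in $\mathcal H$. Also $b'^*1=0$, so $\Pi_Ib'\Gamma_F=0$. For local $v$ it follows that
$$\langle\!\langle v,b\Gamma_F\rangle\!\rangle=E[(\Gamma_v-\Pi_I\Gamma_v)\,b'\Gamma_F].$$
The oscillation is independent of the sites in $I$, so $\|b'\Gamma_F\|_2\le|b'|\,\omega_r(F)$. Now (4.3) gives (4.4).

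*Step 2.* Return to the given $B$, and subtract a constant from $R$ so that $ER=0$. For dyadic $r\ge4$ let $R_r=E[R\mid\eta_x,\ |x|\le\sqrt r]$.

In degree $k$, $\Pi_{I'}$ averages the coefficients over all $k$-subsets of $I'$. For $k\le27$ the coefficients of $R$ sum to $\chi^{k/2}\partial_\rho^kE_\rho R/k!=0$, so those of $R_r$ have a superpolynomially small sum. For $k\ge28$, by Cauchy–Schwarz, averaging multiplies the squared norm by at most $((2\sqrt r+1)/2r)^k$. Hence $Q_r=R_r-\Pi_{I'}R_r$ satisfies $\|Q_r-R\|_2\le Cr^{-7}$.

Put $b_{\le r}=\sum_{n\le r}b_n$ and $e_r=b_{\le r}^*1-Q_r+\tau_1Q_r$. Then $\Pi_Ie_r=0$ and $\|e_r\|_2\le Cr^{-7}$. So
$$b^{(r)}=b_{\le r}-\Pi_I(e_r\,\cdot)$$
is a block operator with $b^{(r)*}1=Q_r-\tau_1Q_r$. By (4.4),
$$\|(b^{(2r)}-b^{(r)})\Gamma_F\|_{-1}\le Cr^{3/2-7}\,\omega_{2r}(F)\le Cr^{-1/2}\sup_{r'}r'^{-5}\omega_{r'}(F).$$
This is summable over dyadic $r$, and (4.4) also bounds $b^{(4)}\Gamma_F$.

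It remains to identify the limit. Trivially $\mathrm{osc}_I\Gamma_F\le C_Fr^2$. So $(b-b^{(r)})\Gamma_F$ is $O(r^{-5})$ in $L^2$, and its dependence on sites beyond $2r$ is superpolynomially small. Its scalar product with each local $v$ therefore tends to zero. $\square$

*Proof of Lemma 6.* Let $h,h'$ differ by a rearrangement in $I=[-r,r]$. Let $a\ge a'$ be height functions that differ at finitely many points, with $a\ge h$ everywhere and $a'\le h'$ on $I$. Then $h'\ge h\wedge a'$. Since $\Phi$ is monotone and commutes with minima,
$$\Phi(h)-\Phi(h')\le(\Phi(h)-\Phi(a'))_+\le\Phi(a)-\Phi(a').$$
The same holds for all shifts of $\Phi$. Taking expectations and summing,
$$\Gamma_F(h)-\Gamma_F(h')\le\Gamma_F(a)-\Gamma_F(a').\tag{4.5}$$

Let $r$ be large, $M=4r+2$ and $N=M^3$. Let $J_\pm$ be the intervals of $N$ sites adjacent to $I$ on the right and left, and let $J=J_-\cup I\cup J_+$. Sample $\eta$ from $\pi_\rho$. Let $\mathcal G$ be the event that the particle numbers $k_\pm$ in $J_\pm$ are within $M^2$ of $\rho N$. By Hoeffding's inequality, $P(\mathcal G^c)\le4e^{-2M}$.

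On $\mathcal G$, form $\eta'$ by moving $M$ uniformly chosen particles of $J_+$ to $M$ uniformly chosen holes of $J_-$. The resulting sub-probability law of $\eta'$ has density at most
$$\max\ \binom N{k_-}\binom N{k_+}\Big/\binom N{k_-+M}\binom N{k_+-M}\le(1+C/M)^{2M}\le C$$
with respect to $\pi_\rho$.

Let $a$ be the height function of $\eta$ with $a_r=2r+1$, and let $a'$ be the result of the moves. Then $a'\le a$, and $a'=a-M$ on $I$. Consider any $h$ with $h_r=0$ whose configuration agrees with $\eta$ outside $I$. It satisfies $a-M\le h\le a$. So the right side of (4.5) bounds $\mathrm{osc}_I\Gamma_F$ on $\mathcal G$. That right side equals $\psi(\eta)-\psi(\eta')$, where $\psi=\Gamma_F-\Pi_J\Gamma_F$.

On $\mathcal G^c$ we use the bound $\mathrm{osc}_J\Gamma_F$, which is independent of $\mathcal G$. By (4.3),
$$\omega_r\le Cr^{9/2}(1+\mathcal D(f))^{1/2}+2e^{-M}\omega_{r+N}.$$
The number $K=\sup_{r\ge r_0}r^{-5}\omega_r$ is finite, because $\omega_r\le C_Fr^2$. For large $r_0=r_0(\rho)$ the last display gives $K\le C(1+\mathcal D(f))^{1/2}+K/2$. For $r<r_0$ use $\omega_r\le\omega_{r_0}$. $\square$

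## 5. Proof of the hard core removal and reduction lemmas

We first show that sparsity removes the usual dependence on the degree. Let $|\xi|_\infty$ be the size of the largest leg. For a tuple $p$ of legs of $\xi$ put
$$\varpi(p,\xi)=\prod_i\log^2(e|\xi|_\infty/|p_i|).$$

Consider a form that replaces $a$ incoming legs $p'$ by $b$ outgoing legs $p$, and leaves the other legs $\xi_0$ unchanged:
$$\mathcal T(v,f)=\int d\xi_0\,dk\iint\overline{\hat v(\xi)}\;t\;\hat f(\xi')\,dp\,dp',\qquad\xi=(p,\xi_0),\quad\xi'=(p',\xi_0).$$
The tuples $p$ and $p'$ are cut into equally many non-empty blocks. Corresponding blocks have equal sums, and $k$ lists these sums. The kernel $t$ may depend on all the variables. The total momentum may be either zero or unconstrained.

**Lemma 11.** *If $v$ and $f$ are $N$-sparse, then*
$$|\mathcal T(v,f)|^2\le(CN)^{a+b}\,\|v\|^2\|f\|^2\,\sup_{k,\xi_0}\iint|t|^2\,\varpi(p,\xi)\,\varpi(p',\xi')\,dp\,dp'.$$

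*Proof.* Apply Cauchy–Schwarz in $(p,p')$, and then in $(k,\xi_0)$. The factor containing $v$ is $\int|\hat v(\xi)|^2\sum_p\varpi(p,\xi)^{-1}d\xi$, where $p$ runs over $b$-tuples of legs of $\xi$. By sparsity the sum is at most $(CN\sum_ii^{-2})^b$. The factor containing $f$ is bounded in the same way. $\square$

Let $p$ be one block of $b$ legs with sum $k$, and fix all other legs. Up to a factor $e^{Cb^2}$, the quantity $|\xi|^{-2}\varpi(p,\xi)$ is at most $|p|_\infty^{-2}\varpi(p,p)$. By Hölder's inequality the region $|p|_\infty\asymp\varrho$ contributes at most $e^{Cb^2}\varrho^{d(b-1)-2}$ to its integral. Since $|p|_\infty\ge|k|/b$,
$$\int\frac{\varpi(p,\xi)}{|\xi|^2}\,dp\le I_b(k):=\begin{cases}C|k|^{-2},&b=1,\\ C|k|^{-1},&b=2,\ d=1,\\ C\log(C/|k|),&b=m,\\ e^{Cb^2},&b>m,\end{cases}\tag{5.1}$$
and
$$\int\frac{|p|^2}{|\xi|^2}\,\varpi(p,\xi)\,dp\le e^{Cb^2}.\tag{5.2}$$

*Proof of Lemma 8.* Given a tuple $x$, place its points one at a time, moving each in the direction $e_1$ until it finds a free site. As usual for this parking rule, the final set $\Lambda(x)$ does not depend on the order. Put $\tilde v(x)=v(\Lambda(x))$.

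*Step 1: a weighted bound.* Call two points of $x$ *close* if their distance is at most one. Let $M(x)$ be the largest number of disjoint close pairs. Let $K(\Lambda)$ be the number of sites of $\Lambda$ in horizontal runs of length at least two.

A maximal run of length $l\ge2$ comes from $l$ points lying in that run. After a maximal family of disjoint close pairs is removed from them, at most $\lceil l/2\rceil$ points remain. So $K(\Lambda(x))\le6M(x)$. At most $4^{K(\Lambda)}$ multisets give the same $\Lambda$, and each has weight at most one in the norm of $\mathcal F$. Hence $\|e^{-6M}\tilde v\|\le\|v\|$.

For gradients, park the moving point last. For a unit vector $e$ and $\Lambda=\Lambda(x')$,
$$\tilde v(e,x')-\tilde v(0,x')=v(\Lambda\cup\{y\})-v(\Lambda\cup\{y'\}),\qquad|y|,|y'|\le K(\Lambda)+2 .$$
For fixed $y,y'$, the squares of these differences sum over $\Lambda\not\ni y,y'$ to at most $C|y-y'|^2\mathcal D(v)$. This follows by writing the exchange as a product of nearest neighbour exchanges. Therefore
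$$\sum_n\frac1{(n-1)!}\sum_{x'}e^{-12M(x')}|\tilde v(e,x')-\tilde v(0,x')|^2\le C\sum_K4^Ke^{-2K}(K+2)^{2d+2}\,\mathcal D(v)\le C\mathcal D(v).$$

*Step 2: the weight is bounded on sparse functions.* Let $\Psi$ be symmetric, square summable and $N$-sparse, with no translation invariance. Let $Q_i(x)$ count the ordered $i$-tuples of disjoint close pairs. Lemma 11, with $a=b=2$ and bounded $t$, gives $\langle\Psi,Q_1\Psi\rangle\le CN^2\|\Psi\|^2$.

Fixing the positions of one pair leaves an $N$-sparse function of the other points. By induction, $\langle\Psi,Q_i\Psi\rangle\le(CN^2)^i\|\Psi\|^2$. Since $\binom Mi\le Q_i/i!$, the binomial expansion of $e^{12M}$ gives
$$\|e^{6M}\Psi\|\le e^{CN^2}\|\Psi\|.$$

*Step 3.* Let $g$ be $\tilde v$ or its gradient in the first variable. Apply Step 2 to $P_Ng$ with the first point fixed at the origin; omitting that point changes $M$ by at most one. Then
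$$\|P_Ng\|^2=\langle P_Ng,g\rangle\le e^{CN^2}\|P_Ng\|\,\|e^{-6M}g\|.$$
Since $P_N$ commutes with gradients, Step 1 completes the proof. $\square$

*Proof of Lemma 9.* *Step 1: an expansion.* Write $A=\sum_xA_x$, where $A_x$ rearranges particles in a box $I+x$ and $A_x1=0$. For finitely supported $\alpha$ let $e_\alpha=\prod_y(1+\alpha_y\hat\eta_y)$. By independence,
$$E[e_\alpha Ae_\beta]=\sum_xp_x(\alpha,\beta)\prod_{y\notin I+x}(1+\alpha_y\beta_y).$$
Here $p_x$ is a polynomial in the variables of $I+x$. It vanishes when $\beta$ is constant on $I+x$. As formal power series,
$$E[e_\alpha Ae_\beta]=\mathcal V\;e^{\mathcal W}\;e^{\sum_y\alpha_y\beta_y},\tag{5.3}$$
$$\mathcal V=\sum_x\frac{p_x}{\prod_{y\in I+x}(1+\alpha_y\beta_y)},\qquad\mathcal W=\sum_{i\ge2}\frac{(-1)^{i-1}}i\sum_y(\alpha_y\beta_y)^i .$$

Let $V_{ba}(x,y)$ be the symmetric kernel of the part of $\mathcal V$ of degree $b$ in $\alpha$ and $a$ in $\beta$. It is supported on tuples of bounded diameter, has $\ell^1$ norm at most $C^a$ per site, and vanishes unless $|a-b|\le C$.

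The vanishing of $p_x$ gives $V_{b0}=0$ and $\sum_yV_{ba}(x,y)=0$. Since $A^*=-A$, we have $V_{ba}(x,y)=-V_{ab}(y,x)$. So only $a,b\ge1$ occur, and the symbol $\hat V_{ba}(p,p')$, defined for $\sum p=\sum p'=k$, vanishes if $p=0$ or $p'=0$. In particular it is $O(|p||p'|)$ on $k=0$. Expanding in $k$, and using $|k|\le\min(b|p|,a|p'|)$, we get
$$\hat V_{ba}=\mathrm i\,\gamma_{ba}\cdot k+O(C^a|p||p'|),\qquad\gamma_{ba}=\gamma_{ab}\in\mathbb R^d,\quad|\gamma_{ba}|\le C^a.\tag{5.4}$$

The part of $\mathcal V$ linear in $\beta$ is $\sum_y\beta_yE[e_\alpha A\hat\eta_y]$. Now $A\eta_0$ is the divergence of a local current with mean $j(\theta)$. The degree $b$ coefficients of that current sum to $\chi^{b/2}j^{(b)}(\rho)/b!$. So $\gamma_{b1}$ is a non-zero constant times $j^{(b)}(\rho)$. In case (b) this gives $\gamma_{21}=\gamma_{12}=0$. We put $\gamma=m!\,\gamma_{m1}$.

In (5.3) replace each monomial $\alpha_{x_1}\cdots\alpha_{x_b}\beta_{y_1}\cdots\beta_{y_a}$ by $\tilde v(x)f(y)$, and sum modulo translations. The left side is multilinear, so it becomes $\langle\!\langle v,A\iota f\rangle\!\rangle$. The right side becomes a sum of forms $\mathcal T(\tilde v,f)$. Each has one *main block*, carrying a symbol $\hat V_{b_0a_0}$. It may also have *contact blocks* from $e^{\mathcal W}$, each with a constant symbol and with $i\ge2$ legs on each side. The last factor of (5.3) supplies the unchanged legs.

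In each degree this sum is finite. So $A$ is bounded there, and the identity extends from local $f$ by continuity. The symmetric part of $L$ is also bounded in each degree, by (2.2). Hence elements of finite degree are in the domain of $L$.

*Step 2: the transport term.* On combs the legs $k_i$ sum to zero in $\mathbb R^d$, so $\big(\sum_i\mathrm i\gamma_{11}\cdot k_i\big)\hat f=0$. Pair the restriction of this zero function with $v$, and expand by $E[e_\alpha e_\beta]=e^{\mathcal W}e^{\sum\alpha_y\beta_y}$. Grouping the $k_i$ by blocks gives an expansion of the type (5.3). Its main blocks have $i\ge1$ legs on each side and symbols $(-1)^{i-1}i^{-1}\,\mathrm i\gamma_{11}\cdot k$. After subtracting it we may assume that $\gamma_{11}=0$, and (5.4) still holds.

*Step 3: each remaining term is bounded.* The terms with no contact block, $\{a_0,b_0\}=\{1,m\}$ and symbol $\mathrm i\gamma_{m1}\cdot k$ add up to $\langle\tilde v,(\mathcal A-\mathcal A^*)f\rangle$.

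Consider any other term, with $a$ incoming and $b\le a+C$ outgoing legs in all. As $\xi'$ is a comb, $\xi$ is $(m+b)$-sparse. By Lemmas 8 and 11, the term is at most $e^{Ca^2}\sqrt X\,\|v\|_1\|f\|_1$, where
$$X=\sup_{k,\xi_0}\iint_{\xi'\text{ a comb}}\frac{|\hat V|^2}{|\xi|^2|\xi'|^2}\,\varpi(p,\xi)\,\varpi(p',\xi')\,dp\,dp' .$$

Bound the weight of each contact leg $p_i$ by the integrable function $\log^2(C/|p_i|)$. By (5.2), the error term of (5.4) contributes at most $e^{Ca^2}$ to $X$. By (5.1), its linear term contributes at most $e^{Ca^2}|k|^2I_{a_0}(k)I_{b_0}(k)$, where $k$ now denotes the sum of the main block.

This is bounded in $k$ unless one of $a_0,b_0$ equals $1$ and the other is at most $m$. Among those cases only $\{a_0,b_0\}=\{1,m\}$ has a non-zero linear term, and then a contact block is present. Suppose $a_0=1$; the case $b_0=1$ is symmetric. For any incoming contact leg $p_i'$,
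$$\frac{|k|^2}{|\xi'|^2}\,\varpi(k,\xi')\,I_m(k)\le C\log\frac C{|\xi'|_\infty}\le C\log\frac C{|p_i'|},$$
and this extra logarithm is integrable. Thus $X\le e^{Ca^2}$ in all cases.

*Step 4: summation over $a$.* The set of $g$-tuples that can occur among the legs of a comb has measure at most
$$g!\prod_{i\le g}Ce^{-ci\log i}\le e^{Cg^2-c'g^2\log g}.$$
Let $a\ge12$. If $a_0\le a/2$, the incoming contact blocks have at least $a/4$ free momenta. If $a_0>a/2$, the incoming main block has that many, and the integrands in (5.1) and (5.2) have $L^2$ norm at most $e^{Ca^2}$, uniformly in $k$. In either case, Cauchy–Schwarz in these momenta improves Step 3 to
$$X\le e^{Ca^2-ca^2\log a}.$$
The coefficients of the terms with $a$ incoming legs have total absolute value at most $C^a$. So the sum over all terms converges. $\square$

*Proof of Lemma 10.* Both functions to be estimated are $2m$-sparse. So we may apply Lemma 11, with the kernel divided by $|\xi|\,\Omega(\xi')^{1/2}$. Let the incoming comb $\xi'$ have last cluster $z$, and put $r=|z|=e^{-s}$.

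*The operator $\mathcal A-\mathcal B$.* It replaces a leg $k$ by $p=k/m+z'$, where $\sum z'_i=0$. At least two legs of $\xi'$ have size $\ge cr$, so $|\xi|\asymp r+|z'|$. The region $|z'|\le r$, and each dyadic annulus outside it, contributes $O(1)$ to $\int|\xi|^{-2}\varpi(p,\xi)\,dp$. The whole integral is therefore at most $Cs$.

Call $z'$ *allowed* if it is a cluster of depth $\prec s$. The $z'$ that are not allowed contribute at most $C\log s$. Indeed, the depth conditions exclude $O(\log s)$ annuli. In an annulus of depth $s'$, the condition on $\min|z_i'|$ excludes a fraction $O(s'^{-2})$. By Hölder's inequality this fraction contributes $O(s'^{-3/2})$, which is summable.

We now bound the squared kernel times $\varpi(k,\xi')$ in three cases.

1. If $k$ is not new, then $|k|\le2rs^{-10}$, and the bound is $Cr^2s^{-19}$.
2. If $k$ is the new leg near $z_i$ and $z'$ is allowed, the kernel is $\mathrm i\gamma\cdot(k-z_i)$ and $\varpi(k,\xi')\le C\log^2s$. The bound is again $Cr^2s^{-19}$.
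3. If $k$ is that leg and $z'$ is not allowed, the bound is $C\big((\gamma\cdot z_i)^2+r^2s^{-20}\big)\log^2s$.

After integration in $p$, the first two cases give at most $Cr^2$ and the third at most $C\Omega(\xi')$, as required.

*The operator $\mathcal A^*-\mathcal B^*$.* It merges $m$ legs $p'$ into one leg $k$. If these are the new legs, the kernel is adjoint to that of case 2, and the form is at most $C\|v\|_1\|f\|_1$.

Otherwise $\xi_0$ contains a new leg. The outgoing factor $|k|^2|\xi|^{-2}\varpi(k,\xi)$ is bounded, so it remains to bound $\int\varpi(p',\xi')\,\Omega(\xi')^{-1}dp'$ for fixed $\xi_0$. Note that $r\asymp|p'|+|\xi_0|$.

In $d=2$ the two new legs have comparable sizes, so $|p'|\le C|\xi_0|$. Since $\Omega\ge r^2$, the integral is bounded.

In $d=1$ we have $|\xi_0|\ge r/(2s^2)$. Hence $s\asymp\bar s:=\log(1/|\xi_0|)$ and $|p'|\le C\bar s^2|\xi_0|$. This gives $\int r^{-2}\varpi\,dp'\le C\log\bar s$. Since $\Omega\ge cr^2\log^3s$ in this dimension, the integral is again bounded. $\square$

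## 6. Appendix: Green–Kubo formula

Let $N_y(t)$ count the jumps from $0$ to $y$ up to time $t$, and let $J(t)=\sum_yy_1N_y(t)$. Formula (2.1) also defines a seminorm on functionals of the stationary process, and this seminorm is invariant under time shifts. All spatial sums below converge by finite speed of propagation.

**Lemma 12.**

*(i) $\sum_xx_1S(x,t)=tj_1'(\rho)$ and $\chi\,tD(t)=\|J(t)\|^2$.*

*(ii) $(\chi\hat D(\lambda))^{1/2}=(2\sigma(\lambda))^{1/2}+O(1)$.*

*(iii) $D(t)\le C\hat D(1/t)$. If $\hat D(1/t)\asymp\varphi(t)$ for large $t$, with $\varphi\ge1$ increasing, then $D(t)\asymp\varphi(t)$ for large $t$.*

*Proof.* (i) Conservation of particles gives
$$\sum_x\psi(x)(\eta_x(t)-\eta_x(0))=\sum_{x,y}(\psi(x+y)-\psi(x))\,\tau_xN_y(t).$$
Take $\psi(x)=e^{\mathrm ikx_1}$. Comparing covariances with $\eta_0(0)$ at order $k$ gives $\sum x_1S=\partial_\rho E_\rho J=tj_1'(\rho)$. Comparing variances per site at order $k^2$ gives $\chi\sum x_1^2S=\sum_x\mathrm{Cov}(J,\tau_xJ)$. Since $\sum S=1$, (i) follows.

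(ii) The martingale $J(t)-\int_0^tW(\eta(s))\,ds$ is orthogonal to its spatial shifts, so its squared norm is at most $Ct$. Moreover
$$\lambda^2\int_0^\infty e^{-\lambda t}\,\Big\|\int_0^tW(\eta(s))\,ds\Big\|^2dt=2\sigma(\lambda).$$
The triangle inequality gives (ii).

(iii) Put $V(t)=\sqrt{tD(t)}$. By (i) and stationarity, $|V(t+s)-V(t)|\le V(s)$. Averaging over $s\in[0,t]$ gives
$$V(t)^2\le\frac2t\int_0^{2t}V(s)^2ds\le Ct\,\hat D(1/t).$$
This proves the upper bounds. Splitting $[0,s]$ into intervals of length $t$ and a remainder now gives $V(s)\le(s/t)V(t)+C\sqrt{t\varphi(t)}$. Hence, for $0<\varepsilon<1$,
$$c\,\varphi(t)\le\hat D(\varepsilon/t)\le4\varepsilon^{-1}D(t)+C\varepsilon\,\varphi(t).$$
A small fixed $\varepsilon$ gives the lower bound. $\square$
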